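\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[text={6in,8.5in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Ha{\mathbb{H}}
\def\tR{\tilde{\R}}
\def\tB{\tilde{B}}
\def\rp{\mathbb{RP}}
\def\s{\mathfrak{s}}
\def\t{\mathfrak{t}}
\def\LE{\mathfrak{LE}}
\def\N{\mathcal{N}}
\def\eZ{\tfrac{1}{8}\Z}
\def\im{\operatorname{im}}
\def\swf{\operatorname{SWF}}
\def\pin{\operatorname{Pin}(2)}

\begin{document}

\title[An additive lift of the Rokhlin invariant]{An additive lift of the Rokhlin invariant and the triangulation of manifolds}
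\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the mod $2$ K-theory of $\pin$-equivariant Seiberg-Witten Floer spectra, we lift the Rokhlin invariant to a homomorphism from the homology cobordism group to a totally ordered abelian group. The lift satisfies a Fr{\o}yshov-type inequality. It follows that every homology $3$-sphere of Rokhlin invariant one has infinite order in the homology cobordism group, and that a closed topological manifold of dimension at least five can be triangulated if and only if its Kirby-Siebenmann class has an integral lift.
\end{abstract}

\maketitle

\section{Introduction}

Whether a high-dimensional topological manifold is homeomorphic to a simplicial complex depends on the structure of a group from low-dimensional topology. This is the group $\theta^H_3$ of oriented integral homology $3$-spheres up to smooth homology cobordism, together with the Rokhlin homomorphism $\mu:\theta^H_3\to\Z/2$. Galewski-Stern \cite{GS} and Matumoto \cite{Mat} proved that a closed manifold $M$ of dimension $\geq 5$ is triangulable exactly when its Kirby-Siebenmann class $\Delta(M)$ is in the image of
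\begin{equation}\label{eq:gsm}
\mu_*:H^4(M;\theta^H_3)\longrightarrow H^4(M;\Z/2).
\end{equation}
To turn this into a computable criterion, one has to know the values of $\mu$ on the torsion of $\theta^H_3$.

Recall that the Rokhlin invariant of a spin $3$-manifold $(Y,\s)$ is $\mu(Y,\s)=\sigma(W)/8\in\eZ/2\Z$, for any smooth compact spin filling $W$. In \cite[Theorem 1.1]{Man}, Manolescu constructed an invariant $\beta(Y,\s)\in\eZ$ of spin rational homology spheres that changes sign with the orientation, reduces to $-\mu$, and increases by at least $b_2/8$ along negative-definite spin cobordisms. He deduced that $\mu$ vanishes on elements of order two, so that non-triangulable manifolds exist in all dimensions $\geq5$. A second proof was given by F.~Lin \cite{FLin}.

However, $\beta$ is not additive. For example, it equals $-1$ on $\Sigma(2,3,7)$ and vanishes on all even multiples of that manifold \cite{Sto2}. Its properties therefore leave room for elements of Rokhlin invariant one whose order is a multiple of four. The problem of excluding them is raised by Quinn \cite{Quinn} and by Manolescu \cite[Section 3]{ICM}. This has been done for special classes of homology spheres: by Saveliev for Seifert fibered ones \cite{Sav}, and by Lin-Ruberman-Saveliev under a hypothesis on monopole Floer homology \cite{LRS}. See also the recent infinite order criteria of Ue \cite{Ue}.

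Our main result is that Manolescu's three properties can be achieved by an \emph{additive} invariant, provided that one enlarges $\eZ$ by infinitesimals.

\begin{theorem}\label{thm:main}
There is a totally ordered abelian group $\Gamma$ with the following property. Order $\Lambda=\eZ\times\Gamma$ lexicographically, and identify $\eZ$ with $\eZ\times\{0\}$. Then reduction modulo $2\Z$ extends to a homomorphism $r:\Lambda\to\eZ/2\Z$, and there is an invariant $\xi(Y,\s)\in\Lambda$ of spin rational homology $3$-spheres, such that:
\begin{enumerate}
\item $\xi(Y_0\#Y_1,\s_0\#\s_1)=\xi(Y_0,\s_0)+\xi(Y_1,\s_1)$ and $\xi(-Y,\s)=-\xi(Y,\s)$;
\item $r(\xi(Y,\s))=-\mu(Y,\s)$;
\item for every smooth negative-definite spin cobordism $(W,\t)$ from $Y_0$ to $Y_1$,
$$\xi(Y_1,\t|_{Y_1})\geq\xi(Y_0,\t|_{Y_0})+\tfrac18 b_2(W).$$
\end{enumerate}
\end{theorem}

Rounding $\xi$ recovers the statement of Manolescu's theorem (Remark~\ref{rem:round}). Since ordered groups have no torsion, additivity gives more:

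\begin{corollary}\label{cor:order}
Every homology $3$-sphere of Rokhlin invariant one has infinite order in $\theta^H_3$. More generally, if a connected sum of one or more copies of a spin rational homology sphere $(Y,\s)$ bounds a smooth spin rational homology ball, then $\mu(Y,\s)=0$. Moreover, $\mu:\theta^H_3\to\Z/2$ lifts to a homomorphism with values in the $2$-adic integers.
\end{corollary}

For instance, if $q$ is odd, then $1/q$ surgery on any knot of Arf invariant one has infinite order. As anticipated in \cite{Quinn,ICM}, Corollary~\ref{cor:order} eliminates the group $\theta^H_3$ from the triangulation criterion:

\begin{corollary}\label{cor:tri}
A closed topological manifold $M$ of dimension $\geq5$ admits a simplicial triangulation if and only if $\Delta(M)$ is the reduction of a class in $H^4(M;\Z)$.
\end{corollary}

The obstruction provided by \cite{Man} is $\operatorname{Sq}^1\Delta(M)$, which measures the failure of $\Delta(M)$ to lift to $\Z/4$. In Example~\ref{ex:manifolds} we give non-triangulable manifolds on which it vanishes.

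The construction of $\xi$ draws on two lines of earlier work. All of the gauge theory is contained in Manolescu's Floer spectrum and cobordism maps \cite{Man}, which we use through Stoffregen's local equivalence group \cite{Sto1,Sto2}. The idea of ordering a group of Floer-theoretic objects, by showing that either an object or its dual has a generator of a special kind, is due to Hom \cite{Hom} in knot Floer homology. It was brought to homology cobordism by Dai-Hom-Stoffregen-Truong \cite{DHST}, and our operator $\omega$ below is the analogue of theirs. Their order, however, is not known to detect the Rokhlin invariant. We also note that K-theory was applied to Floer spectra in \cite{ManK,JLin}, in order to prove $10/8$-type inequalities.

The new ingredient is an identity in mod $2$ K-theory. Let $X$ be a Conley index representing the Floer spectrum. Its $S^1$-equivariant Borel theory is a module over $\F_2[[U]]$, whose restriction to the fixed points is an ideal $(U^k)$. When $Y$ is a homology sphere of finite order, the parity of $k$ is $\mu(Y)$. In ordinary mod $2$ cohomology the element $j\in\pin$ fixes $U$, but in K-theory it sends $U^k$ to $U^k+kU^{k+1}+\cdots$, and so it sees this parity. We show that the same coefficient $k$ is computed by the square of an operation $y$ of odd degree (Proposition~\ref{prop:square}). We then order spaces according to whether they have a $j$-invariant generator that is annihilated by $y$, in a suitable sense. If both $X$ and its dual have one, the identity forces $k$ to be even.

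\section{Mod 2 K-theory of spaces of type SWF}\label{sec:K}

This section contains only algebraic topology. It is applied to three-manifolds in Section~\ref{sec:floer}.

\subsection{Conventions}\label{sec:conv}
Let $G=\pin=S^1\cup jS^1\subset\Ha$. It acts on $\Ha$ by left multiplication, and on $\tR$ through the sign character of $G/S^1$. Following \cite{Man}, a \emph{space of type $\swf$ at level $s$} is a pointed finite $G$-CW complex $X$ such that $X^{S^1}$ is $G$-homotopy equivalent to $(\tR^s)^+$ and $G$ acts freely on $X-X^{S^1}$. A \emph{local map} between two such spaces is a $G$-map, defined after suspending both by the same sum of copies of $\R$, $\tR$ and $\Ha$, that is a $G$-homotopy equivalence on $S^1$-fixed sets.

Smash products of spaces of type $\swf$ are of type $\swf$, and each space $X$ of type $\swf$ has an equivariant Spanier-Whitehead dual $X'$ of type $\swf$; see \cite[Section 2]{Sto2}. Duality is a symmetric relation. It provides a stable $G$-map
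\begin{equation}\label{eq:eta}
\eta:R^+\longrightarrow X\wedge X',
\end{equation}
for some representation $R$, which is also a non-equivariant duality \cite[Ch.~III]{LMS}.

We write $\F=\Z/2$, and let $K^*$ denote complex K-theory \emph{with coefficients in $\F$}, graded by $\Z/2$. Thus $K^0(\mathrm{pt})=\F$ and $K^1(\mathrm{pt})=0$. This theory has an associative, unital product that is bilinear over integral K-theory \cite{AT,Str}, and we fix one. The product is not commutative, and we will never exchange two factors unless one of them is the reduction of an integral class. Since the coefficients form a field, the K\"unneth map is an isomorphism for finite complexes.

\subsection{Borel K-theory}
For any pointed finite $G$-CW complex $X$, set
$$V(X)=\tilde K^*(X),\qquad H(X)=\tilde K^*(EG_+\wedge_{S^1}X).$$
We omit $X$ from the notation when it is clear. Since $S^1$ is connected, $j$ acts on $V$ as an involution, so
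$$\omega=1+j:V\to V$$
has square zero. The group $H$ is a module over $K^*(BS^1)=\F[[U]]$, where $U=\lambda-1$ and $\lambda$ is the tautological line bundle. The cofibration $S^1_+\to S^0\to\C^+$ and the Thom isomorphism give an exact sequence
\begin{equation}\label{eq:gysin}
\cdots\longrightarrow H\xrightarrow{\ U\ }H\xrightarrow{\ \rho\ }V\longrightarrow H\xrightarrow{\ U\ }\cdots,
\end{equation}
in which $\rho$ is restriction to a fiber. Let $H_{\mathrm{tors}}$ be the $\F[[U]]$-torsion submodule, and define graded subspaces $T\subseteq Z\subseteq V$ by
$$Z=\rho(H),\qquad T=\rho(H_{\mathrm{tors}}).$$
The product $H(X_0)\times H(X_1)\to H(X_0\wedge X_1)$ commutes with $U$ in both variables. Hence, in $V(X_0\wedge X_1)=V(X_0)\otimes V(X_1)$, we have
\begin{equation}\label{eq:prod}
Z\otimes Z\subseteq Z,\qquad T\otimes Z+Z\otimes T\subseteq T.
\end{equation}

The deck transformation of $EG\times_{S^1}X\to EG\times_GX$ induces an involution $\iota$ of $H$, with $\rho\iota=j\rho$. Conjugation by $j$ inverts $S^1$, so on $K^*(BS^1)$ we have $\iota\lambda=\lambda^{-1}$, that is, $\iota U=U/(1+U)$.

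Now let $X$ be of type $\swf$ at level $s$. Then $H(X^{S^1})=\tilde K^*(BS^1_+\wedge S^s)$ is a copy of $\F[[U]]$ in degree $s$. Since $j$ acts on $S^s$ with degree $\pm1$, the involution on this copy is $f(U)\mapsto f(U/(1+U))$. The group $H(X/X^{S^1})$ is finite, because it is the K-theory of the orbit space. Therefore $H$ is finitely generated, and the restriction
$$H\longrightarrow H(X^{S^1})=\F[[U]]$$
has kernel $H_{\mathrm{tors}}$ and image $(U^k)$, for some integer $k=k(X)\geq0$. It follows that
\begin{equation}\label{eq:line}
Z/T\cong H/(UH+H_{\mathrm{tors}})\cong(U^k)/(U^{k+1})
\end{equation}
is one-dimensional and lies in degree $s$. If $H_{\mathrm{tors}}$ is a sum of $t$ nonzero cyclic modules, then \eqref{eq:gysin} gives
\begin{equation}\label{eq:dims}
\dim T=t,\qquad\dim Z=t+1,\qquad\dim V=2t+1.
\end{equation}

By the Thom isomorphism, $k$ is unchanged under suspension by $\R$ or $\tR$. It increases by $2$ under suspension by $\Ha$, whose Euler class is $U^2$ times a unit.

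\begin{lemma}\label{lem:local}
If $f:X_0\to X_1$ is a local map, then $k(X_0)\leq k(X_1)$. If equality holds, then $f^*$ induces an isomorphism on $Z/T$.
\end{lemma}

\begin{proof}
The restriction $H(X_1)\to H(X_1^{S^1})\cong H(X_0^{S^1})$ factors through $H(X_0)$, so $(U^{k(X_1)})\subseteq(U^{k(X_0)})$. The second claim follows from \eqref{eq:line}.
\end{proof}

The next lemma is the reason for using K-theory.

\begin{lemma}\label{lem:first}
Let $X$ be of type $\swf$, let $x\in H$, and suppose that $z=\rho(x)$ satisfies $\omega z=0$. Then $(1+\iota)x=Ux_1$ for some $x_1\in H$, and $\rho(x_1)\equiv k(X)z\pmod T$.
\end{lemma}

\begin{proof}
Since $\rho((1+\iota)x)=\omega z=0$, the class $x_1$ exists by \eqref{eq:gysin}. Write the restriction of $x$ to the fixed set as $cU^k+O(U^{k+1})$. We have $(1+\iota)U^m=mU^{m+1}+O(U^{m+2})$ for all $m$, so $x_1$ restricts to $kcU^k+O(U^{k+1})$. Now apply \eqref{eq:line}.
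\end{proof}

\subsection{A secondary operation}
Let $X$ again be any pointed finite $G$-CW complex. Consider the quotients of the unit sphere $S(\Ha)$ by the left actions of $S^1$ and $G$:
$$\tB=S^1\backslash S(\Ha)=S^2,\qquad B=G\backslash S(\Ha)=\rp^2.$$
The map $\pi:\tB\to B$ is the antipodal double cover. Over $B$ we have the bundle $X_B=S(\Ha)\times_GX$, with a section given by the basepoint. For a finite CW pair $(A,A_0)$ with a map to $B$, let $X_A$ be the pullback bundle, view $A$ as its section, and put
$$h^*(A,A_0)=K^*(X_A,X_{A_0}\cup A).$$
This is a cohomology theory on pairs over $B$, and a module over $K^*$. The theories for $X_0$ and $X_1$ pair to the theory for $X_0\wedge X_1$.

A lift of a point $p\in B$ to $\tB$ identifies the fiber over $p$ with $X$ up to the action of $S^1$. It thus gives an identification $h^*(p)=V$, and the other lift changes this by $j$. Likewise, for a disk $D$ with a map to $\tB$, both $h^*(D)$ and $h^*(D,\partial D)$ are identified with $V$, the latter with a degree shift. Orientations play no role, as we work over $\F$. If $A$ is $\tB$ or a circle in $\tB$, extension by zero from a disk of codimension zero in $A$ defines a map
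$$\sigma_A:V\to h^*(A),$$
which does not depend on the disk.

Let $D\subset\tB$ be a hemisphere, with boundary $C$, and let $L=\pi(C)$ be the corresponding projective line. The monodromy around $L$ is $j$, so the exact sequence of the pair $(L,\mathrm{pt})$ reads
\begin{equation}\label{eq:wang}
V\xrightarrow{\ \omega\ }V\xrightarrow{\ \sigma_L\ }h^*(L)\longrightarrow V\xrightarrow{\ \omega\ }V,
\end{equation}
where $\sigma_L$ is extension by zero from an arc. Over $C$ the monodromy is trivial, and every class in $h^*(C)$ can be written uniquely as $v_D+\sigma_C(w)$, where $v_D$ is the restriction of $v\in V=h^*(D)$.

Given $v\in\ker\omega$, use \eqref{eq:wang} to extend it to $\bar v\in h^*(L)$, and write
\begin{equation}\label{eq:y}
\pi^*\bar v=v_D+\sigma_C(w).
\end{equation}
The extension $\bar v$ can be changed exactly by the classes $\sigma_L(c)$, and $\pi^*\sigma_L(c)=\sigma_C(\omega c)$. So the possible values of $w$ form one coset of $\im\omega$, which we denote by $y(v)$. We obtain a linear map of odd degree
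$$y:\ker\omega\longrightarrow V/\im\omega,$$
natural under $G$-maps. (It is the differential $d_2$ in the Atiyah-Hirzebruch spectral sequence for $h^*(B)$.) The map $y$ does not depend on $D$. Indeed, right multiplication by $S(\Ha)$ acts on $X_B$, respects the identifications with $V$, and is transitive on hemispheres.

\begin{lemma}\label{lem:leibniz}
For $i=0,1$, let $v_i\in V(X_i)$ satisfy $\omega v_i=0$, and let $w_i$ represent $y(v_i)$. Then $w_0\otimes v_1+v_0\otimes w_1$ represents $y(v_0\otimes v_1)$.
\end{lemma}

\begin{proof}
Multiply the two equations \eqref{eq:y}. The product of $\sigma_C(w_0)$ and $\sigma_C(w_1)$ vanishes, because these classes can be supported on disjoint arcs.
\end{proof}

Let $R$ be a real representation of $G$. Its restriction to $S^1$ is the sum of a trivial and a complex representation, so the generator $u$ of $V(R^+)=\F$ lifts to a Thom class in $H(R^+)$. We have $\omega u=0$, and $y(u)=0$ for degree reasons. By the Thom isomorphism and Lemma~\ref{lem:leibniz}, multiplication by $u$ on either side identifies the data $(V,Z,T,\omega,y)$ of $X$ with those of its suspension by $R$. In particular, these data are natural under stable $G$-maps.

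\subsection{Duality}
Let $X$ and $X'$ be dual spaces of type $\swf$, and write $V',Z',T'$ for the vector spaces associated to $X'$. The map \eqref{eq:eta} induces a perfect homogeneous pairing
$$\langle\ ,\ \rangle:V\otimes V'\to V(R^+)=\F.$$

\begin{lemma}\label{lem:dual}
With respect to this pairing:
\begin{enumerate}
\item[(a)] $T^\perp=Z'$ and $Z^\perp=T'$;
\item[(b)] $(\ker\omega)^\perp=\im\omega$, and hence $(Z\cap\ker\omega)^\perp=T'+\im\omega$;
\item[(c)] $\langle y(v),v'\rangle=\langle v,y(v')\rangle$ whenever $\omega v=0$ and $\omega v'=0$;
\item[(d)] the kernel of $\sigma_{\tB}:V\to h^*(\tB)$ is contained in $T$.
\end{enumerate}
Parts (a) and (b) also hold with the roles of $V$ and $V'$ exchanged.
\end{lemma}

\begin{proof}
Since $T(R^+)=0$, equation \eqref{eq:prod} gives $\langle T,Z'\rangle=\langle Z,T'\rangle=0$. As $\dim V=\dim V'$, part (a) follows from the dimension count \eqref{eq:dims}. The pairing is $j$-invariant, so $\omega$ is self-adjoint, which gives (b). It also shows that both sides of (c) are well defined. They are equal by Lemma~\ref{lem:leibniz}, because $y$ vanishes for $R^+$.

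For (d), suspend $X'$ so that $\eta$ is an actual map. Suppose $\sigma_{\tB}(v)=0$, and let $z'\in Z'$. The class $z'$ extends over $BS^1$, and hence over $\tB\subset BS^1$. Multiplying $\sigma_{\tB}(v)$ by such an extension gives $\sigma_{\tB}(v\otimes z')=0$. Pulling back by $\eta$, we get $\sigma_{\tB}(\langle v,z'\rangle)=0$ in the theory associated to $R^+$. In that theory $\sigma_{\tB}$ is injective: its kernel is the image of the coboundary $h^*(\mathrm{pt})\to h^{*+1}(\tB,\mathrm{pt})$, which is an endomorphism of odd degree of the one-dimensional space $V(R^+)$. Thus $v$ annihilates $Z'$, and $v\in T$ by (a).
\end{proof}

In particular, $\langle e,e'\rangle=1$ for all $e\in Z\setminus T$ and $e'\in Z'\setminus T'$.

\begin{lemma}\label{lem:smash}
Let $X_0,X_1$ be of type $\swf$, and let $e_i\in Z(X_i)\setminus T(X_i)$. Then $e_0\otimes e_1$ lies in $Z(X_0\wedge X_1)\setminus T(X_0\wedge X_1)$. Moreover, $k(X_0\wedge X_1)=k(X_0)+k(X_1)$.
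\end{lemma}

\begin{proof}
The class $e_0\otimes e_1$ is in $Z$ by \eqref{eq:prod}. Choose $e_1'\in Z(X_1')\setminus T(X_1')$. If $e_0\otimes e_1$ were in $T$, then so would be $e_0\otimes e_1\otimes e_1'$. Pulling back by $\mathrm{id}\wedge\eta$ would give $e_0\otimes u\in T(X_0\wedge R^+)$, contrary to $e_0\notin T(X_0)$.

By \eqref{eq:line}, a class $x\in H$ restricts to $U^k$ times a unit exactly when $\rho(x)\notin T$. Applying this to lifts of $e_0$ and $e_1$, and to their product, gives the formula for $k$.
\end{proof}

\subsection{The square of the operation}
We first describe a second way in which $y$ arises from the double cover $\pi$.

\begin{lemma}\label{lem:mobius}
Suppose that $a\in h^*(B)$ restricts to $\sigma_L(w)$ on a projective line $L$, where $\omega w=0$. Then $\pi^*a=\sigma_{\tB}(w_1)$ for some representative $w_1$ of $y(w)$.
\end{lemma}

\begin{proof}
Let $E\subset B$ be a small round disk centered at a point of $L$. The closure $N$ of its complement is a M\"obius band. Its core is a projective line $L_1$, and $I=L\cap N$ is a fiber of $N\to L_1$.

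Since $a$ vanishes on $E$, it comes from a class $b\in h^*(B,E)=h^*(N,\partial N)$. By \eqref{eq:wang}, the restriction of $b$ to $h^*(L,L\cap E)=h^*(I,\partial I)=V$ differs from $w$ by a coboundary from $h^*(L\cap E)$. As $h^*(E)\cong h^*(L\cap E)$, we can change $b$ by a coboundary from $h^*(E)$ so that this restriction is exactly $w$.

Multiplication by $2$ is zero on $K^*$, so $K^1(N,\partial N)=\tilde K^1(\rp^2)$ contains a class $\tau$ restricting to the generator of $K^1(I,\partial I)$. This is a Thom class. By Mayer-Vietoris, multiplication by $\tau$ is an isomorphism from $h^*(L_1)=h^*(N)$ to $h^{*+1}(N,\partial N)$. Hence $b=\tau\cdot\bar w$, where $\bar w\in h^*(L_1)$ extends $w$.

Let $D_1$ be a hemisphere bounded by $C_1=\pi^{-1}(L_1)$. By \eqref{eq:y}, on the annulus $\pi^{-1}(N)\cong C_1\times I$ we have
$$\pi^*b=\pi^*\tau\cdot w_{D_1}+\pi^*\tau\cdot\sigma_{C_1}(w_1),$$
with $w_1$ representing $y(w)$. The class $\pi^*a$ is the extension of $\pi^*b$ by zero. The second term is supported on a square, the product of an arc of $C_1$ with $I$, and it extends to $\sigma_{\tB}(w_1)$. For the first term, consider the disk $D_2=D_1\cup\pi^{-1}(N)$. The factor $w_{D_1}$ extends over $D_2$, while the extension of $\pi^*\tau$ by zero lies in $K^1(D_2,\partial D_2)=0$. So the first term contributes nothing.
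\end{proof}

We will use the transfer $\pi_!$ of the double cover $X_{\tB}\to X_B$, and of its restriction over $L$. It commutes with restriction and with extension by zero, and it satisfies $\pi^*\pi_!=1+\iota$ and $\pi_!\pi^*a=\pi_!(1)\cdot a$, where $\iota$ is induced by the deck transformation; see \cite[Ch.~4]{Adams}. Over $L$ this gives
\begin{equation}\label{eq:transfer}
\pi_!\sigma_C=\sigma_L,\qquad\pi_!\pi^*=0.
\end{equation}
For the second identity, note that $K^0(L)=K^0(\mathrm{pt})=\F$, and that $\pi_!(1)$ restricts to $2=0$ at a point.

\begin{proposition}\label{prop:square}
Let $X$ be of type $\swf$, let $z\in Z\cap\ker\omega$, and let $w$ be any representative of $y(z)$. Then $\omega w=0$, and
$$y(w)\equiv k(X)\,z\pmod{T+\im\omega}.$$
\end{proposition}

\begin{proof}
Choose $x\in H$ with $\rho(x)=z$, and write $(1+\iota)x=Ux_1$ as in Lemma~\ref{lem:first}. We use the same letters for the restrictions of $x$ and $x_1$ to $h^*(\tB)=\tilde K^*(S(\Ha)_+\wedge_{S^1}X)$.

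Since $x$ is defined over $D$, we have $x|_C=z_D$, and similarly $(\iota x)|_C=(jz)_D=z_D$. By the definition of $y$, there is an extension $\bar z\in h^*(L)$ with
\begin{equation}\label{eq:key}
\pi^*\bar z=x|_C+\sigma_C(w).
\end{equation}
Both $\pi^*\bar z$ and $x|_C$ are fixed by $\iota$, whereas $\iota\sigma_C(w)=\sigma_C(jw)$. As $\sigma_C$ is injective, we get $\omega w=0$.

Applying $\pi_!$ to \eqref{eq:key} and using \eqref{eq:transfer}, we find that $(\pi_!x)|_L=\sigma_L(w)$. Lemma~\ref{lem:mobius}, with $a=\pi_!x$, then yields a representative $w_1$ of $y(w)$ such that
$$\sigma_{\tB}(w_1)=\pi^*\pi_!x=(1+\iota)x=Ux_1.$$
On $\tB=\mathbb{CP}^1$, the class $U$ is the generator of $\tilde K^0(S^2)$, which is supported on a disk. Therefore $Ux_1=\sigma_{\tB}(\rho(x_1))$. By Lemma~\ref{lem:dual}(d) and Lemma~\ref{lem:first}, we conclude that $w_1\equiv\rho(x_1)\equiv k(X)z$ modulo $T$.
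\end{proof}

\subsection{Nonpositive spaces}

\begin{definition}
Let $X$ be of type $\swf$. A \emph{good generator} for $X$ is an element $e\in Z\setminus T$ such that $\omega e=0$ and $y(e)$ has a representative in $T$. We call $X$ \emph{nonpositive} if it has a good generator.
\end{definition}

This property is unaffected by suspension.

\begin{proposition}\label{prop:cone}
Let $X_0$ and $X_1$ be of type $\swf$.
\begin{enumerate}
\item[(a)] If both are nonpositive, then so is $X_0\wedge X_1$.
\item[(b)] If $X_1$ is nonpositive, $k(X_0)=k(X_1)$, and there is a local map $f:X_0\to X_1$, then $X_0$ is nonpositive.
\end{enumerate}
\end{proposition}

\begin{proof}
The tensor product of two good generators is good, by Lemma~\ref{lem:smash}, Lemma~\ref{lem:leibniz} and \eqref{eq:prod}. In (b), the map $f^*$ takes a good generator to a good generator, by naturality and Lemma~\ref{lem:local}.
\end{proof}

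\begin{proposition}\label{prop:dichotomy}
Let $X$ and $X'$ be dual spaces of type $\swf$.
\begin{enumerate}
\item[(a)] At least one of them is nonpositive.
\item[(b)] If both are nonpositive, then $k(X)$ is even.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $A=Z\cap\ker\omega$ and $A'=Z'\cap\ker\omega$. These are graded subspaces, with annihilators $T'+\im\omega$ and $T+\im\omega$ by Lemma~\ref{lem:dual}. Let $s,s'$ be the levels of $X,X'$, and fix $e_0'\in Z'\setminus T'$ of degree $s'$. The pairing matches degree $s$ with degree $s'$. An element $e\in A$ is a good generator exactly when
$$\langle e,e_0'\rangle=1\quad\text{and}\quad\langle y(e),A'\rangle=0.$$

(a) Suppose that $X$ has no good generator. Then the functional $\langle\,\cdot\,,e_0'\rangle$ on $A$ vanishes on the common kernel of the functionals $\langle y(\cdot),a'\rangle$, for $a'\in A'$. These form a vector space, so there is an $a'\in A'$ with
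$$\langle e,e_0'\rangle=\langle y(e),a'\rangle\quad\text{for all }e\in A.$$
Since $y$ has odd degree, this identity still holds if we replace $a'$ by its component of degree $s'+1$. Then $a'\in T'$, because $Z'/T'$ lies in degree $s'$.

Let $w'$ represent $y(a')$. By Lemma~\ref{lem:dual}(c), the element $w'+e_0'$ annihilates $A$, so it lies in $T'+\im\omega$. Thus $y(a')$ has a representative $e'\in e_0'+T'=Z'\setminus T'$. Proposition~\ref{prop:square}, applied to $X'$ and $a'$, shows that $\omega e'=0$ and
$$y(e')\equiv k(X')\,a'\equiv0\pmod{T'+\im\omega}.$$
Hence $e'$ is a good generator for $X'$.

(b) Let $e$ and $e'$ be good generators for $X$ and $X'$, and let $w\in T$ represent $y(e)$. By Proposition~\ref{prop:square} we have $w\in A$. Since $e'$ annihilates $T+\im\omega$, the same proposition and Lemma~\ref{lem:dual}(c) give, in $\F$,
$$k(X)=k(X)\langle e,e'\rangle=\langle y(w),e'\rangle=\langle w,y(e')\rangle.$$
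The last term is zero, because $w\in Z$ and $y(e')$ has a representative in $T'$.
\end{proof}

\begin{example}\label{ex:G}
The sphere $S^0$ is nonpositive, with $k=0$. Next, let $\tilde G$ be the unreduced suspension of $G$, which is non-equivariantly $S^1\vee S^2\vee S^2$. The cofibration $G_+\to S^0\to\tilde G$ shows that $H(\tilde G)$ is the sum of the ideal $(U)$ in even degree and of $\F$ in odd degree. So $k(\tilde G)=1$, and $T$ is the whole odd part of $V$. The even part of $Z$ is a $j$-invariant line, whose nonzero element is therefore a good generator. Thus $\tilde G$ is nonpositive and, by Proposition~\ref{prop:dichotomy}(b), its dual is not.
\end{example}

\section{An additive invariant of homology cobordism}\label{sec:floer}

\subsection{Floer spectra up to local equivalence}
Consider triples $(X,m,n)$, with $X$ of type $\swf$, $m\in\Z$ and $n\in\frac1{16}\Z$. Such a triple stands for the formal desuspension of $X$ by $m$ copies of $\tR$ and $n$ copies of $\Ha$. Accordingly, it is identified with $(\Sigma^{\tR}X,m+1,n)$ and with $(\Sigma^{\Ha}X,m,n+1)$. Two triples are \emph{locally equivalent} if these moves bring them to the form $(X_0,m,n)$ and $(X_1,m,n)$, with local maps $X_0\to X_1$ and $X_1\to X_0$. The equivalence classes $[X,m,n]$ form an abelian group $\LE$, in which the sum is given by smash product and the inverse by duality \cite{Sto1,Sto2}.

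The following statement collects everything we need from Seiberg-Witten theory.

\begin{theorem}[Manolescu \cite{Man}, Stoffregen \cite{Sto1,Sto2}]\label{thm:input}
Each spin rational homology $3$-sphere $(Y,\s)$ determines a class $\swf(Y,\s)=[X,m,n]\in\LE$, such that:
\begin{enumerate}
\item[(a)] $\swf$ takes connected sums to sums, and orientation reversal to inversion;
\item[(b)] $2n\equiv\mu(Y,\s)\pmod{2\Z}$;
\item[(c)] if $(W,\t)$ is a smooth negative-definite spin cobordism from $Y_0$ to $Y_1$, then the classes $\swf(Y_i,\t|_{Y_i})$ have representatives $(X_i,m_i,n_i)$ with $n_0-n_1=b_2(W)/16$, for which there is a local map $X_0\to X_1$.
\end{enumerate}
\end{theorem}

In the notation of \cite[Section 3]{Man}, the space $X$ is the Conley index $I^\nu_\tau$, and
$$m=\dim_{\R}V^0_\tau(\tR),\qquad n=\dim_{\Ha}V^0_\tau(\Ha)+\tfrac12n(Y,\s,g).$$
Part (b) and the duality statement are in \cite[Section 3.5]{Man}, and part (c) is the cobordism map of \cite[Section 3.6]{Man}. For the connected sum formula, see \cite{Sto2}.

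\subsection{Definition and properties of the invariant}
Let $\N\subset\LE$ be the set of classes $[X,m,n]$ with $X$ nonpositive. Spaces with local maps in both directions have the same $k$ by Lemma~\ref{lem:local}, so Proposition~\ref{prop:cone}(b) shows that this condition is independent of the representative. The set $\N$ contains zero and is closed under addition by Proposition~\ref{prop:cone}(a). By Proposition~\ref{prop:dichotomy}(a), we have $\N\cup-\N=\LE$. Consequently,
$$\Gamma=\LE/(\N\cap-\N)$$
is a totally ordered abelian group, in which the image of $\N$ is the set of elements $\leq0$. All the classes $[S^0,m,n]$ lie in $\N\cap-\N$. Thus the image of $[X,m,n]$ in $\Gamma$ depends only on $X$, and we denote it by $[X]$.

By Lemma~\ref{lem:smash} and the behavior of $k$ under suspension, the quantities $k(X)-2n\in\eZ$ and $k(X)\bmod2$ define homomorphisms on $\LE$. By Proposition~\ref{prop:dichotomy}(b), the second one descends to $\Gamma$. We can therefore define a homomorphism on $\Lambda=\eZ\times\Gamma$ by
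$$r(q,[X])=q-k(X)\pmod{2\Z}.$$
It restricts to the usual reduction on $\eZ$. If $\swf(Y,\s)=[X,m,n]$, we set
\begin{equation}\label{eq:xi}
\xi(Y,\s)=\bigl(k(X)-2n,\ [X]\bigr)\in\Lambda.
\end{equation}
The first coordinate is a K-theoretic version of the Fr{\o}yshov invariant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Formula \eqref{eq:xi} defines a homomorphism $\LE\to\Lambda$, so (1) follows from Theorem~\ref{thm:input}(a). We have $r(\xi(Y,\s))=-2n$, so (2) follows from Theorem~\ref{thm:input}(b).

For (3), choose representatives and a local map $f:X_0\to X_1$ as in Theorem~\ref{thm:input}(c). Then
$$\xi(Y_1,\t|_{Y_1})-\xi(Y_0,\t|_{Y_0})-\tfrac18b_2(W)=\bigl(k(X_1)-k(X_0),\ [X_1]-[X_0]\bigr).$$
The first coordinate is nonnegative by Lemma~\ref{lem:local}, and we are done unless it is zero. In that case, let $X_1'$ be dual to $X_1$, and consider the local map
$$f\wedge\mathrm{id}:X_0\wedge X_1'\to X_1\wedge X_1'.$$
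Its source and target have the same $k$, by Lemma~\ref{lem:smash}. The target represents zero in $\Gamma$, so it is nonpositive. By Proposition~\ref{prop:cone}(b), so is the source. This means that $[X_0]-[X_1]\leq0$.
\end{proof}

\begin{remark}\label{rem:round}
Let $b$ range over the coset $-\mu(Y,\s)\subset\eZ$ of $2\Z$. The open intervals $(b-1,b+1)$ are disjoint, and they cover $\Lambda$ except for their endpoints. By property (2), $\xi(Y,\s)$ is not an endpoint. So there is a unique $b=b(Y,\s)$ in this coset with $|\xi(Y,\s)-b|<1$. This number reduces to $-\mu$ and changes sign with the orientation. It also satisfies the inequality in (3). Indeed, the two sides of (3) have the same image under $r$, by the additivity of the signature, and rounding to a fixed coset is monotone. Thus Theorem~\ref{thm:main} implies the statement of \cite[Theorem 1.1]{Man}. We do not assert that $b=\beta$ in general.
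\end{remark}

\subsection{Torsion and triangulations}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Applying (3) to a spin rational homology cobordism and to its reverse shows that $\xi$ is invariant under such cobordisms. Also, $\xi(S^3)=0$ by (1). If the connected sum of $p\geq1$ copies of $(Y,\s)$ bounds a spin rational homology ball, we get $p\,\xi(Y,\s)=0$. Since $\Lambda$ is totally ordered, $\xi(Y,\s)=0$, and then $\mu(Y,\s)=0$ by (2). An integral homology ball is spin, so the first assertion is a special case.

For the last assertion, note that $\mu$ vanishes on torsion, so its restriction to any finitely generated subgroup $A\subset\theta^H_3$ factors through a free abelian group. It therefore lifts to a homomorphism $A\to\Z$. Hence the lifts of $\mu|_A$ to the $2$-adic integers form a nonempty compact Hausdorff space. The inverse limit of these spaces over all $A$ is nonempty, and any of its elements is a lift of $\mu$.
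\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
We must show that the image of \eqref{eq:gsm} consists of the reductions of integral classes. The Poincar\'e sphere defines a homomorphism $\Z\to\theta^H_3$ whose composition with $\mu$ is reduction mod $2$, so the image contains all such classes.

Conversely, $M$ has the homotopy type of a finite complex \cite{KS}, so every class in $H^4(M;\theta^H_3)$ comes from $H^4(M;A)$ for a finitely generated subgroup $A$. We just saw that $\mu|_A$ factors as $A\to\Z\to\Z/2$. Hence the image of the class under $\mu_*$ has an integral lift.
\end{proof}

\subsection{Examples}

\begin{example}
By \cite[Section 3.8]{Man}, we have $\swf(\Sigma(2,3,5))=[S^0,0,-\frac12]$ and $\swf(\Sigma(2,3,11))=[\tilde G,0,0]$. According to Example~\ref{ex:G}, the element $\epsilon=(0,-[\tilde G])\in\Lambda$ is positive, and $r(\epsilon)=1$. We find
$$\xi(\Sigma(2,3,5))=1,\qquad\xi(\Sigma(2,3,11))=1-\epsilon.$$
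The two values differ only by an infinitesimal, which accounts for the difference in Rokhlin invariants. They round to $1$ and $0$, the respective values of $\beta$.
\end{example}

\begin{example}\label{ex:manifolds}
For every $\ell\geq2$, there is a closed, simply connected, non-triangulable manifold $M$ such that $\Delta(M)$ lifts to $H^4(M;\Z/2^\ell)$. In particular, $\operatorname{Sq}^1\Delta(M)=0$.

To construct it, recall that $\pi_4(B\mathrm{Top})\cong\Z\oplus\Z/2$, and that $\Delta$ is nonzero on the element of order two \cite{KS}. This element extends over the Moore space $P=S^4\cup_{2^\ell}e^5$. We obtain a topological $\R^d$-bundle $\zeta$ over $P$, with $d\geq7$ and $\Delta(\zeta)\neq0$. Let $Q$ be the boundary of a smooth regular neighborhood of $P$ in a Euclidean space of large dimension. Let $M$ be the fiberwise one-point compactification of the pullback of $\zeta$ to $Q$.

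The maps $M\to Q\to P$ induce isomorphisms on fundamental groups, and on cohomology in degrees $\leq5$ with any coefficients. Along the zero section, the tangent bundle of $M$ is $TQ\oplus\zeta$, and $TQ$ is stably trivial. Thus $\Delta(M)$ corresponds to the generator of $H^4(P;\Z/2)$. This class lifts to $\Z/2^\ell$, but $H^4(P;\Z)=0$. By Corollary~\ref{cor:tri}, the manifold $M$ has no triangulation.
\end{example}

\section{Further directions}

In \cite{ICM}, Manolescu proposed excluding torsion of Rokhlin invariant one by lifting $\mu$ to a homomorphism $\theta^H_3\to\Z$. We have obtained that conclusion and the resulting triangulation criterion, but we have not constructed such a homomorphism. Our results give integer lifts on all finitely generated subgroups, and a $2$-adic lift on the whole group. A global integer lift would follow if $\Gamma$ were free abelian. Since $\Gamma$ is countable, by Pontryagin's criterion it would be enough to show that its subgroups of finite rank are finitely generated.

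Our argument also leaves open whether $\theta^H_3$ has torsion inside the kernel of $\mu$. An invariant with values in an ordered group cannot detect such elements.

Finally, the definition of $\xi$ uses the Floer spectrum, and not only its mod $2$ chain complex, since Lemma~\ref{lem:first} relies on the formula $\iota U=U/(1+U)$. It would be useful to know whether $\xi$ has a counterpart in $\pin$-monopole Floer homology \cite{FLin}, or in the setting of \cite{DHST}, where more computational tools are available.

\end{document}
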